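\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[shortlabels]{enumitem}
\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cT}{\mathcal T}\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}\newcommand{\cC}{\mathcal C}\newcommand{\cB}{\mathcal B}
\newcommand{\scM}{\mathscr M}\newcommand{\fo}{\mathfrak o}
\newcommand{\Mbar}{\overline{\mathcal M}}\newcommand{\hY}{\widehat Y}\newcommand{\hX}{\widehat X}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\bc}{\mathbf c}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\ind}{ind}
\newtheorem{intthm}{Theorem}\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
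\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A smooth flow category for symplectic field theory in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the SFT moduli spaces of a non-degenerate closed contact manifold admit smooth global Kuranishi charts with corners in every genus. The charts can be chosen compatibly with breaking, for all genera and all Reeb orbits at once. They form a coherently oriented smooth flow category, and exact symplectic cobordisms give flow bimodules. No action bound is needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Symplectic field theory (SFT) \cite{EGH00} studies a contact manifold through punctured holomorphic curves in its symplectization. Their moduli spaces are compactified by buildings \cite{BEH03,CM05}, but they are rarely cut out transversely. This difficulty was overcome for contact homology by Pardon \cite{Par19} and Bao--Honda \cite{BH23}. In arbitrary genus, Fish--Hofer \cite{FH18} describe an approach by polyfolds, and Ishikawa \cite{Ish18} constructs compatible local Kuranishi charts and SFT invariants in characteristic zero.

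Floer homotopy theory, as formulated in \cite{AB24}, needs more rigid input. Each moduli space must be the zero set of one section of one vector bundle over one orbifold. Each boundary face of such a \emph{global Kuranishi chart} must be a product of other charts, up to stabilization. Global charts were introduced in \cite{AMS21}. They were extended to closed curves of higher genus in \cite{AMS23,HS22} and to Hamiltonian Floer theory in \cite{BX22,Rez22}.

Chanda and Hirschi \cite{CH25} brought this theory to contact topology, and theirs is the strongest result on the subject that we know. They construct global charts of class rel--$C^1$ for buildings of genus zero. Using curves with one positive puncture, they obtain a stably complex flow category for each action bound, and then take a colimit along bimodules. Their construction uses genus zero in two ways. First, it frames the domains by line bundles that are determined by their multidegrees. Second, its thickenings submerse onto a space of domains. This cannot be expected in positive genus: if two necks join the same two components, the actions of their orbits fix the asymptotic ratio of their lengths.

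\subsection{Main results}
Let $(Y^{2n-1},\lambda)$ be a closed manifold with a non-degenerate contact form, and let $J$ be a $\lambda$-adapted almost complex structure. Let $\Mbar_g(\Gamma^+,\Gamma^-;\beta)$ be the space of connected $J$-holomorphic buildings of genus $g$ and class $\beta$, asymptotic to the finite collections $\Gamma^\pm$ of Reeb orbits. For a building of Euler characteristic $\chi$, set
\[
\ind=(n-3)\chi+2c_1(\beta)+\mu_{CZ}(\Gamma^+)-\mu_{CZ}(\Gamma^-).
\]

\begin{intthm}\label{thm:A}
For all $g\ge0$, $\Gamma^\pm$ and $\beta$, the following holds.
\begin{enumerate}[\normalfont 1)]
\item $\Mbar_g(\Gamma^+,\Gamma^-;\beta)$ admits a smooth global Kuranishi chart with corners of virtual dimension $\ind-1$. Buildings with $k$ levels lie in codimension $k-1$. Up to equivalence, the chart does not depend on the choices made in its construction.
\item Its orientation line is canonically isomorphic to $\fo_{\Gamma^+}\otimes\fo_{\Gamma^-}^\vee\otimes\fo(\bR)^\vee$.
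\end{enumerate}
\end{intthm}

Here $\fo_\Gamma$ is the tensor product of the orientation lines of the orbits in $\Gamma$, and bad orbits are allowed. The main result is that all these charts can be made to fit together.

\begin{intthm}\label{thm:B}
There is a smooth flow category $\scM^{Y,\lambda}$ whose objects are all pairs $(\Gamma,d)$ of a finite collection of Reeb orbits and an integer. The morphism space from $(\Gamma^+,d^+)$ to $(\Gamma^-,d^-)$ is a smooth global Kuranishi chart for the space of buildings from $\Gamma^+$ to $\Gamma^-$ that have Euler characteristic $d^+-d^-$ and no closed component. The orientation isomorphisms are compatible with composition.
\end{intthm}

These buildings may be disconnected, of any genus, and with any number of positive punctures. The moduli spaces of \cite{CH25} appear in a full subcategory.

\begin{corollary}\label{cor:contact}
The objects $(\Gamma,\#\Gamma)$ span a smooth flow category. Its moduli spaces consist of the buildings in which every component has genus zero and one positive puncture. It contains all Reeb orbits and involves no colimit.
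\end{corollary}

\begin{intthm}\label{thm:C}
Let $\hX$ be an exact symplectic cobordism from $(Y^+,\lambda^+)$ to $(Y^-,\lambda^-)$, with a compatible almost complex structure that is adapted on the ends. Theorem~\ref{thm:A} holds for buildings in $\hX$, with virtual dimension $\ind$, without the factor $\fo(\bR)^\vee$, and with codimension equal to the number of symplectization levels. For any choices made in the construction of $\scM^{Y^\pm,\lambda^\pm}$, the charts can be chosen to form a coherently oriented smooth flow bimodule between these two flow categories.
\end{intthm}

We do not frame the domains. Instead, we give the space of all buildings, holomorphic or not, a sheaf of smooth functions for which an implicit function theorem holds (Theorem~\ref{thm:gluing}). The obstruction bundles are built from Pardon's vector bundles on orbispaces \cite{Par22}. An extension lemma (Lemma~\ref{lem:extend}) makes them compatible with breaking, and it never changes a chart that has already been chosen. This is what removes the action bound.

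\begin{remark}[Sources of the method]
The idea of deforming domain and target together is Ishikawa's \cite{Ish18}. Smoothness is deduced from exponential decay as in \cite{FOOO16,Ish18}. The ambient groupoid and the exponential gluing profile come from polyfold theory \cite{HWZ21}. Gluing by matching boundary values follows \cite{KM07,Sim14}. Pardon points out in \cite{Par22} that his theorem gives global presentations of derived orbifolds. The induction on breaking is modelled on \cite{BX22,Rez22,CH25}. We take the use of orbifolds as objects from \cite{CH25}, where it is attributed to Abouzaid.
\end{remark}

\begin{remark}[What is not proved]
We construct coherent orientations, but not a stable complex lift. In this respect \cite{CH25} gives more on the subcategory of Corollary~\ref{cor:contact}. Like \cite{CH25}, we do not prove that the flow category is independent of $\lambda$ and $J$.
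\end{remark}

\section{Moduli spaces of pseudo-holomorphic buildings}

\subsection{Background}\label{ss:background}
Write $\hY=\bR\times Y$, let $h\colon\hY\to\bR$ be the height, and let $u_Y$ be the $Y$-component of a map $u$ to $\hY$. We call $J$ \emph{adapted} if it is translation invariant, sends $\partial_h$ to the Reeb field, and restricts to a $d\lambda$-compatible complex structure on $\ker\lambda$.

Let $\gamma$ be an orbit of action $\ell$ and multiplicity $m$. Fix a tubular neighborhood of the underlying simple orbit, with a unitary trivialization of $\ker\lambda$. On its $m$-fold cover, times $\bR$, we obtain coordinates in $\bC/i\bZ\times\bC^{n-1}$. We arrange that the first coordinate has real part $h/\ell$, that the trivial cylinder is $(s+it,0)$, and that $J=i$ along it. A nearby map of a cylinder is written
\[
u(s,t)=(s+it,0)+v(s,t),
\]
and we set $\Lambda=\bC\times 0\subset\bC^n$. The map is \emph{asymptotic to $\gamma$} if $v$ tends uniformly to a constant in $\Lambda$. Near the image of an ordinary node we instead use coordinates on $\hY$ with $J(0)=i$, and we set $v=u$ and $\Lambda=\bC^n$.

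An \emph{orbit set} $\Gamma$ is a closed oriented $1$-manifold with a map to $Y$ that, on each component, is an orientation-preserving covering of a simple Reeb orbit. Let $B\Gamma$ be the groupoid of orbit sets isomorphic to $\Gamma$. Its automorphism group is finite: it is generated by deck transformations and by permutations of equal orbits.

\subsection{Buildings}
The buildings in the next definition need not be holomorphic.

\begin{definition}\label{def:building}
A \emph{building} with $k\ge1$ levels consists of the following data.
\begin{enumerate}[(i)]
\item A closed nodal curve $C$, possibly disconnected, with positive and negative punctures, and a surjective \emph{level function} from its irreducible components to $\{1,\dots,k\}$. Level $1$ is the top. A node is \emph{ordinary} if its branches have the same level, and \emph{breaking} otherwise. Nodes and punctures are called \emph{special points}.
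\item A smooth map $u$ from the complement of the special points to $\hY$. It extends continuously over the ordinary nodes, and it is asymptotic to Reeb orbits at the punctures and on both branches of each breaking node. The upper branch is a negative end and the lower branch is a positive end.
\item At each breaking node, an isomorphism between the orbit sets given by the two circles at infinity.
\item An orbit set, whose components are called \emph{strands}.
\end{enumerate}
We require that $u_Y$ be an immersion at some point of each irreducible component that is unstable as a pointed curve. Isomorphisms preserve all the data, except that they may translate each level. We write $\cZ$ for the groupoid of buildings.
\end{definition}

The positive orbit set $\Gamma^+$ of a building consists of its positive punctures and its strands, and likewise for $\Gamma^-$. Genus, connected components and Euler characteristic refer to the punctured surface obtained by smoothing all nodes, with a cylinder added for each strand. The \emph{gap} $j$ lies between levels $j$ and $j+1$.

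The holomorphic objects of $\cZ$ are the stable buildings of \cite{BEH03} with their trivial cylinders deleted. A chain of trivial cylinders through all levels is recorded as a strand. The stability conditions agree, because an unstable nonconstant component other than a trivial cylinder has $\int u^*d\lambda>0$. We use neither an ordering of the punctures nor asymptotic markers. Both can be restored by pulling our charts back along finite covers of $B\Gamma^+\times B\Gamma^-$.

\subsection{Families of buildings}

\begin{construction}\label{con:chart}
A \emph{local model centered at} $x=(C,u)\in\cZ$ depends on the following choices.
\begin{itemize}
\item Immersion points $q_i$ of $u_Y$ that make $C$ stable, and small submanifolds $H_i\subset Y$ of codimension two, transverse to $u_Y$ at $q_i$.
\item A Kuranishi family $\cC\to B$ of the resulting pointed curve \cite[Ch.~XI]{ACG11}, with holomorphic coordinates at the punctures and equations $z_\alpha w_\alpha=\tau_\alpha$ at the nodes $\alpha$. The $\tau_\alpha$ are part of a coordinate system on $B$.
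\item For each level, a section $o_j$ of $\cC$ through a non-special point of that level.
\end{itemize}
Translate the levels so that $h(u(o_j))=0$. At a breaking node we have cylindrical coordinates $z_\alpha=e^{2\pi(s+it)}$ on the upper branch and $w_\alpha=e^{-2\pi(s+it)}$ on the lower branch, and similarly at the punctures. Rescale them so that $v\to0$ on every end and the matching isomorphisms preserve $t$.

Give the gap $j$ a length $R_j=1/r_j$, with $r_j\in[0,\epsilon)$. For a breaking node $\alpha$, let $\ell_\alpha$ be the action of its orbit and let $R_\alpha$ be the sum of the lengths of the gaps that it crosses. Introduce small complex parameters $\kappa_\alpha$ and $\tilde\tau_\alpha$ by
\begin{equation}\label{eq:parameters}
\tau_\alpha=
\begin{cases}
\exp\bigl(-2\pi(R_\alpha/\ell_\alpha+\kappa_\alpha)\bigr)&\text{if $\alpha$ is breaking},\\
\exp\bigl(-2\pi e^{1/|\tilde\tau_\alpha|}\bigr)\,\tilde\tau_\alpha/|\tilde\tau_\alpha|&\text{if $\alpha$ is ordinary}.
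\end{cases}
\end{equation}
Let $P$ be the manifold with corners whose coordinates are the $r_j$, the $\kappa_\alpha$, the $\tilde\tau_\alpha$ and the remaining coordinates of $B$. The map $P\to B$ is smooth, and we pull $\cC$ back to $P$.

On the lower branch of a breaking node we use the coordinate $w_\alpha e^{2\pi\kappa_\alpha}$ from now on. The cylindrical coordinates of the two branches then differ exactly by a shift of $R_\alpha/\ell_\alpha$ in $s$. Placing each level $j$ at height $R_j$ above level $j+1$, we see that the two branches define the same function $v$.

The \emph{necks} are the small regions around the special points where these coordinates have modulus at most $\epsilon_0$. The closure of their complement is the \emph{thick part}. We trivialize it smoothly as $P\times\Sigma$, compatibly with the neck coordinates and the sections $q_i,o_j$.

Let $Z$ be the set of pairs $(\nu,u)$, with $\nu\in P$, of the following kind. The map $u$ is given by a map $\Sigma\to\hY$ and by small continuous functions $v$ on the necks, with values in $\Lambda$ at the special points. These fit together smoothly away from the special points. We impose the \emph{slice conditions}
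\begin{equation}\label{eq:slice}
u_Y(q_i)\in H_i\ \text{transversely},\qquad h(u(o_j))=0.
\end{equation}
Merging the levels across the finite gaps, and keeping the strands of $x$, turns $(\nu,u)$ into a building.

A sequence converges in $Z$ if $\nu$ converges, $u$ converges in $C^\infty_{loc}$ away from the special points of the limit curve, and the graphs of $v$ converge in the Hausdorff distance. This topology is metrizable: use Hausdorff distances between the graphs of $v$ and of cut-off derivatives of $u$.
\end{construction}

Below, $K$ denotes a compact subsurface of the curve of a given point of $Z$ that avoids its special points. By a smooth trivialization we regard $K$ as a subsurface of the nearby curves.

\begin{definition}\label{def:smooth}
A germ of a function on $Z$ is \emph{smooth} if it has the form $\hat f(\nu,u|_K)$ for some $K$ and some smooth function $\hat f$ on an open subset of the Fr\'echet manifold $P\times C^\infty(K,\hY)$.

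A \emph{perturbation term} assigns to each nearby building the $u^*T\hY$-valued $1$-form $z\mapsto m(p,z,u(z))$. Here $p\colon Z\to\bR^N$ is smooth, and $m(p,z,y)\in\operatorname{Hom}_\bR(T_zK,T_y\hY)$ is a smooth function that vanishes near $\partial K$. Perturbation terms form a sheaf $\cF$ of modules over the complex-valued smooth functions, with $i$ acting by $J$.
\end{definition}

\begin{lemma}\label{lem:change}
Let $x\in Z$ and $x'\in Z'$ be points of two local models. An isomorphism $\phi\colon x\to x'$ extends uniquely to a germ of a homeomorphism $y\mapsto y'$, together with a continuous family of isomorphisms $y\to y'$. The parameter $\nu'$ is a smooth function of $y$. Each $u'|_{K'}$ is obtained from some $u|_K$ by an embedding $K'\to K$ and by translations, which depend smoothly on finitely many smooth functions of $y$. In particular, smooth functions and perturbation terms do not depend on the local model.
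\end{lemma}

\begin{proof}
By transversality, the curve of $y$ has unique points near $\phi^{-1}(q'_i)$ that map to $H_i'$, and their positions are smooth functions of $y$. Consider the family $\cC$ with these positions as additional parameters, marked by the new points only. Since $\cC'$ is a Kuranishi family at each of its points, this family is induced from $\cC'$ by a unique holomorphic map extending $\phi$. This gives the embeddings. The heights of the points $o'_j$ give the translations. They also show that $R'_j$ is smooth for the gaps that are finite at $x'$, and that corresponding infinite gaps differ in length by a smooth function $\Delta$. Hence $r'=r/(1+r\Delta)$ is smooth.

At each node of $x$ we have $z'=zg_1$ and $w'=wg_2$ for nonvanishing holomorphic functions $g_1,g_2$ on the total space. Thus $\tau'=\tau g$, where $g=g_1g_2$ is a nonvanishing smooth function of $y$. At a breaking node this gives
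\[
\kappa'=\kappa-\tfrac1{2\pi}\log g-(R'_\alpha-R_\alpha)/\ell_\alpha ,
\]
which is smooth. At an ordinary node it gives
\[
\tilde\tau'=\tilde\tau\,\frac g{|g|}\Bigl(1+|\tilde\tau|\log\bigl(1-\tfrac1{2\pi}e^{-1/|\tilde\tau|}\log|g|\bigr)\Bigr)^{-1},
\]
which is smooth because $e^{-1/|\tilde\tau|}$ is flat. The remaining coordinates of $\nu'$ are clearly smooth.

Near a breaking node, $v'-v$ is given by $\log g_1$ and the translations, so it is continuous on the total space. The same holds at a puncture. Near an ordinary node, $v'$ is obtained from $v$ by a change of coordinates on $\hY$. Hence convergence of graphs is preserved. The inverse map is constructed in the same way from $\phi^{-1}$.
\end{proof}

The local models therefore make $\cZ$ an \'etale topological groupoid.

\begin{lemma}\label{lem:proper}
Let $x_l\to x$ in $Z$ and $x_l'\to x'$ in $Z'$, and let $\phi_l\colon x_l\to x'_l$ be isomorphisms. Then a subsequence is induced, via Lemma~\ref{lem:change}, by an isomorphism $x\to x'$. Consequently the coarse space of $\cZ$ is Hausdorff, the automorphism groups $G_x$ are finite, and $\cZ$ is locally the quotient of a $G_x$-invariant neighborhood of $x$ by $G_x$.
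\end{lemma}

\begin{proof}
Mark the curve of $x_l$ with the points $q_i$ and $\phi_l^{-1}(q'_i)$, counting coincident points once. A subsequence converges in Deligne--Mumford space to a curve $\widehat C$, with contractions $\pi\colon\widehat C\to C$ and $\pi'\colon\widehat C\to C'$.

Let $\bar Y$ be obtained from $Y$ by collapsing to a point each of the finitely many orbits that occur in $Z$ or $Z'$. The maps $u_Y$ and $u'_Y$ induce continuous maps $\bar u\colon C\to\bar Y$ and $\bar u'\colon C'\to\bar Y$, which are nonconstant on unstable components. Convergence of graphs gives $\bar u\pi=\bar u'\pi'$. So both $(C,\bar u)$ and $(C',\bar u')$ are the stabilization of $(\widehat C,\bar u\pi)$. We obtain a biholomorphism $\phi\colon C\to C'$, and $\phi_l\to\phi$ away from the nodes.

Two components lie on the same level exactly when their difference in height stays bounded along the sequence. Thus $\phi$ preserves levels and intertwines $u$ and $u'$ up to translations. It preserves the matching isomorphisms because $\kappa$ and $\kappa'$ converge. On strands, $\phi_l$ is constant after passing to a subsequence. By the uniqueness in Lemma~\ref{lem:change}, $\phi$ induces $\phi_l$ for large $l$.

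Applying this to constant sequences shows that $G_x$ is finite. The other two consequences follow by contradiction.
\end{proof}

On holomorphic buildings, our topology is the one of \cite{BEH03}. Convergence in a local model clearly implies convergence in their sense. For the converse, transversality supplies the points $q_i$. A long holomorphic neck of small energy is uniformly close to a single trivial cylinder or point (\cite{HWZ02}, \cite[\S2.2]{Ish18}), which gives $\kappa\to0$ and the convergence of the graphs.

We often work near a compact subset $L\subset\cZ$. Since the coarse space is Hausdorff, compatible germs along $L$ of functions, bundles or maps glue on a neighborhood of $L$, by shrinking a finite cover. We use this without comment.

\begin{lemma}\label{lem:functions}
\begin{enumerate}[\normalfont 1)]
\item Smooth functions are dense in the continuous functions on any compact subset of a local model. Near a compact set $L\subset\cZ$ there are smooth partitions of unity.
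\item Near the center of a local model, setting $r_j=0$ in $\hat f$ defines commuting operators $\pi_j^*$ on smooth functions and on $\cF$. The germ $\pi_j^*f$ depends only on the restriction of $f$ to $\{r_j=0\}$. Smooth functions or perturbation terms on the faces $\{r_j=0\}$ that agree on intersections extend to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $\nu$, and the values of $u$ along local sections of $\cC$ cut off in $\nu$, separate the points of $Z$. The Stone--Weierstrass theorem gives density. Bump functions follow by composing with a cutoff function and averaging over $G_x$.

For 2), take $K\supset\Sigma$. Any pair $(\nu,u|_K)$ near the center that satisfies \eqref{eq:slice} extends to a nearby point of $Z$. Indeed, extend $u$ slightly beyond $K$ and interpolate to the function $v$ of the center, cut off in the middle of the finite necks. So $f$ determines $\hat f$ on such pairs. As \eqref{eq:slice} does not involve $r$, the operators $\pi_j^*$ are well defined. The same argument applies on a face and to $\cF$. Compatible germs $f_I$ on the corners $\{r_j=0,\ j\in I\}$ are extended by $\sum_{I\ne\emptyset}(-1)^{|I|+1}\pi_I^*f_I$.
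\end{proof}

\subsection{Cutting and stacking}\label{ss:cut}
Cutting a building along a gap produces an upper and a lower building. A breaking node that crosses the gap becomes a puncture of each. A puncture whose end runs across the gap leaves a strand in the other building. Conversely, two buildings can be stacked along an isomorphism between the negative orbit set of the first and the positive orbit set of the second.

Let $Z_1,Z_2$ be local models centered at the two pieces. Plumbing their Kuranishi families gives a local model $Z$ centered at the stacked building. On the face $\{r_j=0\}$ of the new gap, cutting forgets $\kappa_\alpha$ for the nodes that cross the gap. We recover $\kappa_\alpha$ as the difference between the limits of $v$ at the two new punctures. Hence, near the centers,
\begin{equation}\label{eq:cut}
\{r_j=0\}\cong Z_1\times Z_2 .
\end{equation}
Smooth functions and perturbation terms on either factor pull back to restrictions of such objects on $Z$.

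\section{The global Kuranishi chart construction}

A \emph{smooth global Kuranishi chart with corners} for a compact orbispace $M$ is a triple $(\cT,E,s)$ with an isomorphism $s^{-1}(0)\cong M$. Here $\cT$ is the quotient of a smooth manifold with corners by a compact Lie group acting with finite stabilizers, and $s$ is a smooth section of a smooth vector bundle $E\to\cT$. Its \emph{stabilization} by a bundle $W$ is the total space of $W$, with bundle $E\oplus W$ and section $s\oplus\mathrm{id}$. \emph{Equivalence} is generated by isomorphism, stabilization and shrinking $\cT$.

\subsection{Thickenings}

\begin{definition}
A \emph{perturbation datum} on an open subset of $\cZ$ is a Hermitian vector bundle $E$ with smooth transition functions, together with a linear map $\mu\colon E\to\cF$. Its \emph{solution space} is
\[
\cS=\bigl\{(x,e)\in E\ \big|\ (du+\mu_x(e))^{0,1}=0\bigr\},
\]
and we set $s(x,e)=e$.
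\end{definition}

The zero locus of $s$ consists of the holomorphic buildings. For any $(x,e)\in\cS$, the map $u$ is holomorphic near the special points, so $v$ converges exponentially there (Proposition~\ref{prop:neck}).

Let $D_x$ be the linearized Cauchy--Riemann operator of $u$ on the normalization, with fixed domain and a small exponential weight $\delta$. It takes values in $H^2_\delta$. Its domain consists of the sections that lie in $\Lambda+H^3_\delta$ on each cylindrical end and have the same limit on the two branches of each node. By \cite[Lecture~7]{Wen16} and additivity of the index, $D_x$ is Fredholm of index $\ind+3\chi+\#\{\text{punctures}\}$.

\begin{definition}\label{def:regular}
Let $(x,e)\in\cS$, and take a local model centered at $x$. The \emph{linearization} is the derivative of $(\nu,u,e)\mapsto(du+\mu(e))^{0,1}$ in the directions $(\dot\nu,\xi,\dot e)$. Here $\dot\nu$ is tangent to $\{r=\tilde\tau=0\}$, and $\xi$ is a smooth section in the domain of $D_x$ that satisfies the linearized slice conditions.

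The point $(x,e)$ is \emph{regular} if, in some such model, the image of the linearization contains every smooth $(0,1)$-form that is compactly supported away from the special points.
\end{definition}

The next result is proved in Appendix~\ref{app}.

\begin{theorem}\label{thm:gluing}
The set $\cS^{\reg}$ of regular points is open in $\cS$. It is a smooth orbifold with corners of dimension $\operatorname{rank}_\bR E+\ind-1$, with the following properties.
\begin{enumerate}[\normalfont 1)]
\item A continuous map from a manifold with corners to $\cS^{\reg}$ is smooth if and only if, in local models, $\nu$, $e$ and all $u|_K$ are smooth.
\item In a model as in Definition~\ref{def:regular}, the $r_j$ and $\tilde\tau_\alpha$ are part of a coordinate system. The tangent space of $\{r=\tilde\tau=0\}$ is the kernel of the linearization. The limits of $v$ at the punctures are smooth functions.
\end{enumerate}
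\end{theorem}

By 1), the bundle $E$ and the section $s$ are smooth on $\cS^{\reg}$.

\subsection{Obstruction bundles}
We use the following special case of \cite[Theorem~1.1]{Par22}: \emph{a compact separated orbispace carries a complex vector bundle of positive rank whose fiber at each point is a multiple of the regular representation of the isotropy group.}

\begin{lemma}\label{lem:V}
Near any compact $L\subset\cZ$ there is a smooth Hermitian bundle $V$ whose fibers over $L$ contain the regular representation. Any smooth $G_x$-equivariant Hermitian bundle near $x\in L$ embeds isometrically, near $x$, in some $V^{\oplus N}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:proper}, Pardon's theorem applies to $L$ and gives a continuous Hermitian bundle $V_0$, of rank $m$ say. Choose an \'etale cover $U\to L$ with finite fibers $U_x$, made of finitely many pieces of local models, on which $V_0$ has a unitary frame. Choose $\rho\in C_c(U)$ with $\sum_{y\in U_x}\rho(y)^2=1$. Then $\xi\mapsto(\rho(y)\xi)_{y\in U_x}$ embeds $(V_0)_x$ isometrically in $(\bC^m)^{U_x}$.

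The orthogonal projections onto the images have matrix entries given by a compactly supported continuous function $U\times_LU\to\operatorname{End}(\bC^m)$. By Lemma~\ref{lem:functions}, we can approximate it by a compactly supported smooth Hermitian kernel, with error less than $1/4$ in operator norm for every $x$. Near a given point, the new operator is a smooth matrix on those sheets of $U$ that meet its support, and zero on the others. It has no eigenvalue $1/2$. Its spectral subspaces for $(1/2,\infty)$ thus form a smooth bundle $V$, whose fibers over $L$ are equivariantly isomorphic to those of $V_0$.

For the last claim, embed the fiber at $x$ equivariantly, extend the embedding, average over $G_x$, and take the isometric part of the polar decomposition.
\end{proof}

\begin{lemma}\label{lem:enough}
Let $M'\subset L$ be a compact set of holomorphic buildings, and let $O$ be a neighborhood of $M'$. There is a perturbation datum $(V^{\oplus N},\mu)$ near $L$, with $\mu$ supported in $O$, that is regular at $(x,0)$ for all $x\in M'$. These points remain regular after taking the direct sum with any other datum.
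\end{lemma}

\begin{proof}
At $(x,0)$, the linearization is the unperturbed one plus $\dot e\mapsto\mu_x(\dot e)^{0,1}$. This proves the last statement.

Since $D_x$ is Fredholm and the slice conditions have finite codimension, finitely many forms $\eta_1,\dots,\eta_m$ span the compactly supported forms modulo the image of the unperturbed linearization. Extend them to perturbation terms, and define an equivariant map $\bC[G_x]\otimes\bC^m\to\cF$ by $g\otimes e_i\mapsto g_*\eta_i$. Compose it with the projection from some $V^{\oplus N}$ given by Lemma~\ref{lem:V}, and multiply by a bump function. The resulting datum is regular at $(x,0)$, and hence at nearby points by Theorem~\ref{thm:gluing}. Take the direct sum over a finite cover of $M'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, part 1)]
The space $M=\Mbar_g(\Gamma^+,\Gamma^-;\beta)$ is open in the space of holomorphic buildings, and it is compact by \cite[Theorem~10.1]{BEH03}. Apply Lemma~\ref{lem:enough} with $L=M'=M$, and let $\cT$ be a small neighborhood of $M\times0$ in $\cS^{\reg}$. The isotropy groups act faithfully on $V$. So the unitary frame bundle of $V$ over $\cT$ is a manifold with corners, and $\cT$ is its quotient by a unitary group. Thus $(\cT,E,s)$ is a smooth global Kuranishi chart. Its dimension and corners are given by Theorem~\ref{thm:gluing}.

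Let $(E',\mu')$ be a second datum, and let $\cT''$ be the thickening for the direct sum. Each form $\mu'(\dot e')^{0,1}$ lies in the image of the linearization for $(E,\mu)$. Hence the section $e'$ on $\cT''$ is transverse to zero along $M$, on every stratum, and its zero set is $\cT$. Choose a stratum-preserving retraction $\pi$ of a neighborhood onto $\cT$, and identify the bundles with their pullbacks under $\pi$. Then $(\pi,e')$ identifies a neighborhood of $M$ in $\cT''$ with an open subset of $E'|_\cT$. We have $e-\pi^*e=Ae'$ for a smooth bundle map $A$. The automorphism $(e,e')\mapsto(e-Ae',e')$ therefore turns $\cT''$ into a stabilization of $\cT$. The same holds for the thickening of $(E',\mu')$.
\end{proof}

\subsection{Orientations}\label{ss:orient}
Write $\fo$ for graded orientation lines, and use the Koszul sign rule. A Reeb orbit $\gamma$ has a line $\fo_\gamma$, that of a Cauchy--Riemann operator on a plane asymptotic to $\gamma$. The deck group acts on it trivially exactly when $\gamma$ is good. Tensor products give a line $\fo_\Gamma$ on $B\Gamma$. In any genus, capping off the ends gives isomorphisms
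\begin{equation}\label{eq:BM}
\fo(D_x)\cong\fo_{\Gamma^+}\otimes\fo_{\Gamma^-}^\vee .
\end{equation}
They are continuous in families, and compatible with disjoint unions and linear gluing (\cite{BM04}, \cite[Lecture~11]{Wen16}). The conditions on the limits at the ends play no role here, since each $\Lambda$ is complex.

\begin{proof}[Proof of Theorem~\ref{thm:A}, part 2)]
In a local model with $k$ levels, the presentation \eqref{eq:Psi} of $\cT$ gives a continuous isomorphism
\begin{equation}\label{eq:orient}
\fo(T\cT)\otimes\fo(E)^\vee\cong\fo(D_x)\otimes\fo(P)\otimes\bigotimes_i\fo(NH_i)^\vee\otimes\fo(\bR^k)^\vee ,
\end{equation}
where $NH_i$ is the normal space of $H_i$. Orient $NH_i$ by $du_Y$. The space $P$ is the product of complex directions and the $k-1$ gap directions, which we orient by increasing $R_j$. Translating the levels changes the gaps, which gives an exact sequence $0\to\bR\to\bR^k\to\bR^{k-1}\to0$. The right side of \eqref{eq:orient} thus becomes $\fo(D_x)\otimes\fo(\bR)^\vee$, and we apply \eqref{eq:BM}.

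It suffices to compare different models on the locus of one-level buildings without nodes, which is dense by Theorem~\ref{thm:gluing}. There $\tau_\alpha$ is an orientation-preserving function of $\kappa_\alpha$ or $\tilde\tau_\alpha$, and the finite $R_j$ cancel against the height conditions. So we may assume that both models are centered at the given point. Changes of coordinates on $B$ are holomorphic. Adding a point $q$ adds $T_qC$ to $P$ and $NH$ to the constraints, and these cancel by $du_Y$. Two height conditions are joined by linear interpolation. Enlarging the auxiliary spaces in \eqref{eq:Psi} is a stabilization. Hence the isomorphisms agree.
\end{proof}

\section{A flow category and bimodules}

\subsection{Flow categories}

\begin{definition}\label{def:flow}
A \emph{smooth flow category} has objects $\ba$, each with a finite groupoid $B\ba$, and smooth global Kuranishi charts $\scM(\ba,\bc)$ with maps to $B\ba\times B\bc$. The boundary of $\scM(\ba,\bc)$ is the union of finitely many faces $\partial_\bb$, and a point of depth $k$ lies on exactly $k$ of them. There are composition maps
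\[
\scM(\ba,\bb)\times_{B\bb}\scM(\bb,\bc)\longrightarrow\partial_\bb\scM(\ba,\bc).
\]
Each is a \emph{strong equivalence}: the target is identified with a stabilization of the source, and the map is the zero section. The associativity squares commute and are pullback squares.

A \emph{flow bimodule} between two flow categories is a collection of charts whose faces are described in the same way by a left and a right action.
\end{definition}

This is the notion of \cite{AB24} with orbifold objects, as in \cite{CH25}. We absorb the symmetric groups of \cite{CH25} into $B\ba$, and we list the positive end first.

Our objects are the pairs $\ba=(\Gamma_\ba,d_\ba)$ of an isomorphism class of orbit sets and an integer, with $B\ba=B\Gamma_\ba$. Let $M_{\ba\bc}$ be the space of holomorphic buildings from $\Gamma_\ba$ to $\Gamma_\bc$ with $\chi=d_\ba-d_\bc$ and no closed component. By Stokes' theorem, every component has a positive end. This bounds the number of components, the genus and the Hofer energy. So $M_{\ba\bc}$ is compact by \cite[Theorem~10.1]{BEH03}.

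We label a gap of a building by the object $\bb$ given by the orbit set crossing the gap and the Euler characteristic $d_\ba-d_\bb$ of the upper part. Let $\partial_\bb$ denote the locus of buildings that have a gap with label $\bb$. By \S\ref{ss:cut},
\[
\partial_\bb M_{\ba\bc}=M_{\ba\bb}\times_{B\bb}M_{\bb\bc}.
\]
If $M_{\ba\bc}\ne\emptyset$, let $\|\ba\bc\|\ge1$ be the largest number of levels occurring in it. This is finite by compactness. Stacking gives $\|\ba\bc\|\ge\|\ba\bb\|+\|\bb\bc\|$. In particular $M_{\bb\bb}=\emptyset$, so distinct gaps of a holomorphic building have distinct labels.

\begin{remark}
The definitions in \cite{AB24,CH25} also include an energy function. We may take $-\chi+C(\mathcal A(\Gamma_\ba)-\mathcal A(\Gamma_\bc))$, where $\mathcal A$ is the total action and $1/C$ is the least action of an orbit. It is additive and nonnegative, and for fixed $\ba$ it is proper on $\bigsqcup_\bc M_{\ba\bc}$.
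\end{remark}

\subsection{Extending from the boundary}
Let $L\subset\cZ$ be a compact set of buildings from $\ba$ to $\bc$ in which distinct gaps have distinct labels. For a set $I$ of labels, let $\partial_I=\bigcap_{\bb\in I}\partial_\bb$, with $\partial_\emptyset=\cZ$.

\begin{definition}\label{def:system}
A \emph{system} consists of perturbation data $(E_I,\mu_I)$ on $\partial_I$, defined near $L$, and transitive isometric embeddings $E_{I'}\to E_I$ over $\partial_{I'}$ for $I\subset I'$. Writing $Q_{I'}$ for the orthogonal projection of $E_I$ onto $E_{I'}$, we require for all $I',I''\supset I$ that
\[
Q_{I'}Q_{I''}=Q_{I'\cup I''}\ \text{ over }\partial_{I'\cup I''},\qquad\quad \mu_I=\mu_{I'}Q_{I'}\ \text{ over }\partial_{I'}.
\]
A \emph{boundary system} is the same data for $I\ne\emptyset$ only.
\end{definition}

\begin{lemma}\label{lem:extend}
Every boundary system extends to a system.
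\end{lemma}

\begin{proof}
\textbf{Step 1: a local extension of the bundles.} Fix $x\in L$. We consider only the faces through $x$, and for now we ignore $G_x$. The projections commute at $x$, so there are Hermitian spaces $N_{I'}$ with $E_I|_x=\bigoplus_{I'\supset I}N_{I'}$. We claim that near $x$ the bundles can be trivialized so that all embeddings are constant.

We trivialize $E_I$ by downward induction on $I$, straightening the embeddings $E_{I\cup\bb}\to E_I$ one at a time. Suppose they are already constant for certain labels $\bb'$, and let $f$ be the embedding for a further label $\bb$. Set $Q=ff^*$ and $Q^0=Q(x)$. Over $\partial_{I\cup\bb}$, consider the endomorphism
\[
W=fQ^0+(1-Q)(1-Q^0)
\]
of the trivialized bundle $E_I$. It is the identity at $x$. Its unitary part $U$ agrees with $f$ on the image of $Q^0$.

Over $\partial_{I\cup\bb\cup\bb'}$, both $W$ and $W^*$ are the identity on $E_{I\cup\bb'}$. On the subbundle $E_{I\cup\bb\cup\bb'}$ this follows from transitivity. On its orthogonal complement in $E_{I\cup\bb'}$ it holds because $Q$ and $Q^0$ vanish there. So $U$ is also the identity on $E_{I\cup\bb'}$ over this locus. Now change the trivialization of $E_I$ by the extension $\pi_\bb^*U$ of Lemma~\ref{lem:functions}. This makes $f$ constant and does not disturb the earlier embeddings, which proves the claim.

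The constant bundle $\bigoplus_{I\ne\emptyset}N_I$ is now a local choice for $E_\emptyset$.

\smallskip\noindent
\textbf{Step 2: patching.} The conditions on the embeddings $\iota_I\colon E_I\to E_\emptyset$ say two things. First, $\iota_I$ restricts to $\iota_{I'}$ for $I\subset I'$. Second, $\iota_I^*\iota_{I'}$ is the prescribed composite $E_{I'}\to E_{I\cup I'}\to E_I$. Hence, if the $\iota^l$ are solutions with values in bundles $E^l$, and $\sum\rho_l^2=1$, then $\bigoplus_l\rho_l\iota^l$ is a solution with values in $\bigoplus_lE^l$.

The group $G_x$ preserves each face. Applying this observation to the $G_x$-translates of a local solution, with constant weights, gives an equivariant local solution. By Lemma~\ref{lem:V}, we may assume that it takes values in some $V^{\oplus N}$. Applying the observation again, with a partition of unity, gives a solution near $L$.

\smallskip\noindent
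\textbf{Step 3: the perturbation.} The maps $\mu_\bb\iota_\bb^*$ and $\mu_{\bb'}\iota_{\bb'}^*$ agree over $\partial_{\bb\bb'}$, since both equal $\mu_{\bb\bb'}\iota_{\bb\bb'}^*$. By Lemma~\ref{lem:functions} they have a common local extension. Averaging over $G_x$ and patching with a partition of unity gives $\mu_\emptyset$.
\end{proof}

\subsection{The inductive construction}

\begin{proposition}\label{prop:induction}
For all pairs $(\ba,\bc)$ one can choose
\begin{itemize}
\item a compact set $L_{\ba\bc}\supset M_{\ba\bc}$ of buildings from $\ba$ to $\bc$,
\item a perturbation datum $(E_{\ba\bc},\mu_{\ba\bc})$ near $L_{\ba\bc}$,
\item a $\sigma$-compact open set $\cT_{\ba\bc}\subset\cS^{\reg}$ that lies over $L_{\ba\bc}$ and contains $M_{\ba\bc}\times0$,
\item isometric embeddings $\iota_\bb\colon E_{\ba\bb}\boxplus E_{\bb\bc}\to E_{\ba\bc}$ over $\partial_\bb$,
\end{itemize}
all empty when $M_{\ba\bc}$ is empty, such that the following holds.
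\begin{enumerate}[\normalfont(a)]
\item $\partial_\bb L_{\ba\bc}=L_{\ba\bb}\times_{B\bb}L_{\bb\bc}$ for every $\bb$.
\item The embeddings are associative. They make the direct sums $E_{\ba\bb_1}\boxplus\dots\boxplus E_{\bb_k\bc}$, $k\ge0$, with the corresponding sums of the maps $\mu$, into a system.
\item $\partial_\bb\cT_{\ba\bc}=\{(x,e)\mid(x,\iota_\bb^*e)\in\cT_{\ba\bb}\times_{B\bb}\cT_{\bb\bc}\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\|\ba\bc\|$. Only finitely many $\bb$ have both $M_{\ba\bb}$ and $M_{\bb\bc}$ nonempty, and the data for these pairs have already been chosen. Set
\[
L=M_{\ba\bc}\cup\bigcup_\bb L_{\ba\bb}\times_{B\bb}L_{\bb\bc}.
\]
This set is compact. Property (a) for the smaller pairs shows that $L$ satisfies (a), and that distinct gaps of its buildings have distinct labels.

\smallskip\noindent
\textbf{Step 1: the perturbation datum.} The direct sums in (b) with $k\ge1$ form a boundary system, since the conditions can be checked in each summand. Extend it to $(E,\mu)$ by Lemma~\ref{lem:extend}.

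We claim that $(x,e)\in\partial_\bb\cS$ is regular whenever $(x,\iota_\bb^*e)\in\cT_{\ba\bb}\times_{B\bb}\cT_{\bb\bc}$. Take local models in which the two factors are regular, and plumb them. The identification \eqref{eq:cut} also identifies first-order variations, because the variables $\dot\kappa_\alpha$ absorb the matching conditions at the nodes that cross the gap. Under it, the equation for $(x,e)$ is the pair of equations for $(x,\iota_\bb^*e)$. As $\iota_\bb^*$ is onto, the claim follows.

In particular, the non-regular points of $M_{\ba\bc}\times0$ form a compact set disjoint from the boundary. By Lemma~\ref{lem:enough}, we can make them regular by adding a summand whose perturbation vanishes near the boundary. This preserves (b) and the claim. Call the result $(E_{\ba\bc},\mu_{\ba\bc})$. It is defined on a neighborhood $O$ of $L$, which we take so small that it meets no further faces and that $V$ is defined and faithful on it.

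\smallskip\noindent
\textbf{Step 2: the thickening.} Let $\cB_\bb$ be the right side of (c), and let $\cB=\bigcup_\bb\cB_\bb$. By (b) and (c) for the smaller pairs, $\cB_\bb$ and $\cB_{\bb'}$ have the same intersection with $\partial_{\bb\bb'}$. Hence $\cB\cap\partial_\bb=\cB_\bb$, and $\cB$ is open in the boundary of $\cS^{\reg}$. It is $\sigma$-compact, it lies over $L$, and it contains the boundary of $M_{\ba\bc}\times0$.

Since $\cZ$ is locally metrizable, $L$ has a neighborhood basis $O\supset O_1\supset O_2\supset\cdots$. Cover $\cB$ by relatively compact open sets $U_l\subset\cS^{\reg}$, $l\ge1$, such that $\overline{U_l}$ lies over $O_l$ and meets the boundary only in $\cB$. Cover the rest of $M_{\ba\bc}\times0$ by a relatively compact open set $U_0$ whose closure misses the boundary. Set
\[
\cT_{\ba\bc}=\bigcup_{l\ge0}U_l,\qquad L_{\ba\bc}=L\cup\bigcup_{l\ge0}\bigl(\text{image of }\overline{U_l}\text{ in }\cZ\bigr).
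\]
Every neighborhood of $L$ contains all but finitely many of these images, so $L_{\ba\bc}$ is compact. It has the same boundary as $L$, which gives (a). The boundary of $\cT_{\ba\bc}$ is $\cB$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\scM^{Y,\lambda}(\ba,\bc)=(\cT_{\ba\bc},E_{\ba\bc},s)$. It is a global quotient, via the frames of $V$. The two orbit sets of a building give the map to $B\ba\times B\bc$. Every component of a building in $\cT_{\ba\bc}$ has a positive end, if the neighborhoods $O$ are small, so the zero locus is exactly $M_{\ba\bc}$.

By (c), the face $\partial_\bb\cT_{\ba\bc}$ is the total space of the bundle $\ker\iota_\bb^*$ over $\cT_{\ba\bb}\times_{B\bb}\cT_{\bb\bc}$. The section is $s\oplus s\oplus\mathrm{id}$. This identification is a diffeomorphism by Theorem~\ref{thm:gluing}: in one direction it forgets the $\kappa_\alpha$, and in the other it recovers them from the limits of $v$, which are smooth. So the maps $\iota_\bb$ are strong equivalences. They are associative by (b). The associativity squares are pullbacks because $E_\bb\cap E_{\bb'}=E_{\bb\bb'}$, by the condition on the projections.

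Finally, consider \eqref{eq:orient} on the face $\partial_\bb$, in a plumbed local model. It is the tensor product of the isomorphisms for the two factors with the line of the new gap. The stabilizing bundle, the parameters $\kappa_\alpha$ and the matching conditions are complex, so they contribute no sign. The line of the gap cancels one of the two factors $\fo(\bR)^\vee$ through the sequence $0\to\bR\to\bR^2\to\bR\to0$. Compatibility with composition now follows from the compatibility of \eqref{eq:BM} with linear gluing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contact}]
A component of genus $g$ with $p^+\ge1$ positive and $p^-$ negative ends has
\[
\chi=2-2g-p^+-p^-\le p^+-p^-,
\]
with equality exactly when $g=0$ and $p^+=1$. So $d-\#\Gamma$ does not decrease along morphisms, and it stays constant exactly for the buildings in the statement. In particular, every face of a morphism space between objects with $d=\#\Gamma$ is labelled by another such object.
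\end{proof}

\subsection{Flow bimodules from symplectic cobordisms}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We modify Definition~\ref{def:building} as follows. One distinguished level, which may be empty, maps to $\hX$ and is not translated. The levels above and below it map to $\hY^+$ and $\hY^-$. There are no strands, and no breaking node or end of a puncture crosses the distinguished level. On that level, $u$ takes the place of $u_Y$. The empty building is allowed.

In Construction~\ref{con:chart}, the distinguished level has no section $o_j$, and its slices $H_i$ lie in $\hX$. The other levels are merged with it by placing them in the cylindrical ends. For small $r$ and small necks, these levels and all Reeb necks lie where $J$ is translation invariant. So Lemmas~\ref{lem:change} and~\ref{lem:functions} and Appendix~\ref{app} apply unchanged. In Lemma~\ref{lem:proper}, take for $\bar Y$ the compactification of $\hX$ by $Y^\pm$, with the relevant orbits at infinity collapsed. The distinguished level is recognized by having bounded height.

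The number of gaps now equals the number of height conditions. The virtual dimension is therefore $\ind$, and $\fo(\bR)^\vee$ disappears from the orientation line. Compactness is \cite[Theorem~10.2]{BEH03}. The proof of Theorem~\ref{thm:A} now applies.

Let $N_{\ba\bc}$ be the space of holomorphic buildings in $\hX$ from $\ba$ to $\bc$ without closed components. By exactness, every component has a positive end. The faces of $N_{\ba\bc}$ are
\[
M^+_{\ba\bb}\times_{B\bb}N_{\bb\bc}\qquad\text{and}\qquad N_{\ba\bb}\times_{B\bb}M^-_{\bb\bc},
\]
and we record in the label of a gap on which side of $\hX$ it lies. Distinct gaps have distinct labels because $M^\pm_{\bb\bb}=\emptyset$. Keep the given data of Proposition~\ref{prop:induction} for $Y^\pm$, and run its proof for the $N_{\ba\bc}$, by induction on the largest number of gaps. That proof never alters earlier choices. The argument for Theorem~\ref{thm:B} then shows that the charts form a coherently oriented flow bimodule.
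\end{proof}

\appendix
\section{Gluing results}\label{app}

\subsection{Necks}
In the coordinates of \S\ref{ss:background}, the Cauchy--Riemann equation on a neck reads
\[
\partial_sv+F(v)=0,\qquad F(v)=J(t,v)\partial_tv+f(t,v),
\]
where $f(t,c)=0$ for $c\in\Lambda$. At an ordinary node, $f=0$ and $J$ does not depend on $t$.

The operator $A=dF(0)$ is elliptic and self-adjoint, with kernel $\Lambda$. At an ordinary node it is $i\partial_t$. At a Reeb orbit it is the direct sum of $i\partial_t$ on $\bC$ and the asymptotic operator, which is invertible by non-degeneracy. Let $\Pi_+,\Pi_0,\Pi_-$ be the spectral projections of $A$. Fix $\delta>0$ such that $[-2\delta,2\delta]$ contains no nonzero eigenvalue.

For $2\le T<\infty$, the neck is $[0,T]\times S^1$, and the \emph{center} of $v$ is $c=\Pi_0v(T/2,\cdot)$. Its boundary values are $v_0=v(0,\cdot)$ and $v_1=v(T,\cdot+\theta)$, in $H^{5/2}(S^1)$. The twist $\theta$ is arbitrary at ordinary nodes and zero otherwise. For $T=\infty$, the neck is a pair of half-cylinders. We then require $v$ to have the same limit $c\in\Lambda$ on both, and we call this limit the center.

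Let $\|\cdot\|_{k,\delta}$ be the $H^k$-norm with weight $e^{\delta d}$, where $d$ is the distance to the boundary. Let $\|\cdot\|_\ul$ be the supremum of the $H^3$-norms over segments of length one.

\begin{proposition}\label{prop:neck}
There are $\epsilon,C>0$, independent of $T$ and $\theta$, with the following properties.
\begin{enumerate}[\normalfont(a)]
\item Every solution with $\|v\|_\ul\le\epsilon$ satisfies $\|v-c\|_{3,2\delta}\le C(\|\Pi_+v_0\|+\|\Pi_-v_1\|)$. For $(c,\zeta_+,\zeta_-)$ in a fixed small ball, there is exactly one such solution with center $c$, $\Pi_+v_0=\zeta_+$ and $\Pi_-v_1=\zeta_-$.
\item This solution depends smoothly on $(c,\zeta)$, and on $(T,\theta)$ for finite $T$. On a collar of the boundary of fixed width, it differs from the solution for $T=\infty$ by an $H^3$-valued function of $(c,\zeta,T,\theta)$ whose derivatives of every order, including zero, are $O(e^{-\delta T/2})$.
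\item The parameters $(c,\zeta)$ are smooth functions of the boundary values.
\end{enumerate}
The same holds for a single half-cylinder.
\end{proposition}

\begin{proof}
\textbf{Step 1: the linear problem.} On functions $w$ with center $0$, consider
\[
w\mapsto(\partial_sw+Aw,\ \Pi_+w_0,\ \Pi_-w_1).
\]
We claim that this is an isomorphism from the weighted space $H^3$ to the sum of the weighted space $H^2$ and the boundary data. The bounds are uniform in $T$, for either weight $\delta$ or $2\delta$.

Expand in eigenfunctions of $A$. For an eigenvalue $\sigma\ne0$, integrate from the left end if $\sigma>0$ and from the right end if $\sigma<0$. The Green kernel is bounded by $e^{-|\sigma||s-s'|}$, and $d$ is $1$-Lipschitz. For the right side $g$, Young's inequality gives
\[
\|w_\sigma\|\le C|\sigma|^{-1}\|g_\sigma\|+C|\sigma|^{-1/2}|\zeta_\sigma|
\]
in the weighted $L^2$-norm. For $\sigma=0$, integrate from the middle, or from infinity if $T=\infty$. The weight decreases along the path of integration, so Young's inequality gives $\|\Pi_0w\|\le C\|\Pi_0g\|$. Multiplying the first estimate by $|\sigma|^3$ and summing bounds the $t$-derivatives of $w$. The equation bounds the other derivatives.

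\smallskip\noindent
\textbf{Step 2: the nonlinear problem.} Since $f(t,c)=0$, we can write
\[
F(c+w)-Aw=B_1(t,c,w)\partial_tw+B_2(t,c,w)w,
\]
where the $B_i$ are smooth and vanish at $(c,w)=0$. As $H^2$ is an algebra on each segment,
\begin{equation}\label{eq:quadratic}
\|F(c+w)-Aw\|_{2,\delta}\le C(|c|+\|w\|_\ul)\|w\|_{3,\delta}.
\end{equation}
All derivatives of this map are bounded on a fixed ball, uniformly in $T$, and the same holds for the weight $2\delta$.

The implicit function theorem now solves $\partial_sw+F(c+w)=g$, with boundary data $\zeta$, on balls of uniform size. Call the solution $w=S(c,\zeta,g)$. All derivatives of $S$ are uniformly bounded.

For finite $T$, Step 1 and \eqref{eq:quadratic} give the estimate in (a), by absorbing the nonlinear term. For $T=\infty$, apply this estimate to finite segments of each half-cylinder and let their length tend to infinity. The estimate places $v-c$ in the ball where $S$ is the only solution. This proves (a).

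Since $S(c,0,0)=0$, the map $(c,\zeta)\mapsto(\Pi_0v_0,\zeta)$ is a local diffeomorphism on a ball of uniform size. This proves (c).

\smallskip\noindent
\textbf{Step 3: dependence on $T$ and $\theta$.} Fix $(T,\theta)$. Let $\rho(s)$ increase from $0$ to $1$ on $|s-T/2|\le1/2$, with $\rho(T/2)=1/2$. Pull back the solution for $(T+T',\theta+\theta')$ along
\[
(s,t)\mapsto(s+T'\rho(s),\,t+\theta'\rho(s)).
\]
The result is a function $c+w$ on the fixed neck, with the same center and boundary data. It solves
\[
\partial_sw+F(c+w)=g,\qquad g=\rho'\cdot\bigl(\theta'\partial_tw-T'F(c+w)\bigr).
\]
This equation depends smoothly on $(T',\theta')$. By the implicit function theorem for the weight $2\delta$, the function $w$ is smooth in $(c,\zeta,T',\theta')$ with uniformly bounded derivatives, and hence so is $g$.

Since $g$ is supported in the middle of the neck, all its derivatives are $O(e^{-\delta T/2})$ in the norm $\|\cdot\|_{2,\delta}$. Now apply the chain rule to $w=S(c,\zeta,g)$ for the weight $\delta$. Every derivative of $w$ that involves $T'$ or $\theta'$ is $O(e^{-\delta T/2})$.

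Integrating in $T$, we see that the restriction to any fixed collar converges as $T\to\infty$, with all its derivatives and at the stated rate. By the estimate in (a), the limit is a solution for $T=\infty$ with the same $(c,\zeta)$. Uniqueness gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:gluing}}
Fix $y=(x,e)\in\cS$ and a local model centered at $x$. Trivialize $E$, and write $\mu(e)=m(p,z,u(z))e$ with $p=\hat p(\nu,u|_K)\in\bR^N$.

Let $D'$ be the derivative of the equation in $u$, with $\nu$, $p$ and $e$ held fixed. It differs from $D_x$ by a compactly supported term of order zero. Choose a finite-dimensional complex space $E'$ of compactly supported forms that spans the cokernel of $D'$, and extend these to terms $m'(z,u(z))e'$. Shrink the necks so that $K$ and all supports lie in the interior of $\Sigma$, and so that $\|v\|_\ul\ll\epsilon$ on slightly longer necks.

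\smallskip\noindent
\textbf{Step 1: $p$ as a free variable.} Take as unknowns $\nu,p,e,e'$, a map $u\in H^3(\Sigma,\hY)$, and parameters $(c,\zeta)$ for each neck. Consider the equations
\begin{equation}\label{eq:banach}
\begin{gathered}
\bigl(du+m(p,z,u)e+m'(z,u)e'\bigr)^{0,1}=0\quad\text{on }\Sigma,\\
u|_{\partial\Sigma}=\text{the boundary values of the neck solutions}.
\end{gathered}
\end{equation}
Up to additive constants, the necks have length $T=R_\alpha/\ell_\alpha$ at breaking nodes and $T=e^{1/|\tilde\tau_\alpha|}$ at ordinary nodes. In the second case the twist is given by $\arg\tilde\tau_\alpha$. We have $\partial_{r_j}=-R_j^2\partial_{R_j}$, and $R_j\le R_\alpha$ whenever $\alpha$ crosses the gap $j$. So each derivative in $r_j$ costs at most a power of $T$, and the same is true for $\tilde\tau_\alpha$. By Proposition~\ref{prop:neck}(b), the boundary values are therefore smooth on all of $P$. Thus \eqref{eq:banach} is a smooth equation between fixed Banach manifolds.

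We claim that its derivative in $(u,c,\zeta,e')$ has the same kernel and cokernel as $D'\oplus m'$. On each neck, the linearized operator is onto, and its kernel is the tangent space to the family of neck solutions. So the derivative has the same kernel and cokernel as $D'\oplus m'$ acting on continuous sections that are $H^3$ on either side of $\partial\Sigma$. The cut along $\partial\Sigma$ changes neither of them. Indeed, by the trace theorem, any piecewise $H^2$ form differs from an $H^2$ form by $D'$ of such a section. And such a section is $H^3$ whenever its image is $H^2$. This proves the claim, and the same argument applies at nearby solutions.

Hence the solutions of \eqref{eq:banach} near $y$ form a manifold with corners $\widetilde\cT$. It submerses onto $P\times\bR^N\times E_x$, with fibers of dimension $\ind D_x+\dim_\bR E'$. By Proposition~\ref{prop:neck}(c), it is a submanifold of the space of tuples $(\nu,p,e,e',u|_\Sigma)$.

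By interior elliptic regularity with parameters and Proposition~\ref{prop:neck}(b), the glued maps are smooth, and each $u|_K$ is a smooth function from $\widetilde\cT$ to $C^\infty(K,\hY)$. By Proposition~\ref{prop:neck}(a), the graphs of $v$ vary continuously.

Conversely, take a solution that is close to $y$ in the topology of $Z$. It is $H^3$-close to $y$ on $\Sigma$. On the necks, $v$ is uniformly small, so $\|v\|_\ul\le\epsilon$ by elliptic estimates. By Proposition~\ref{prop:neck}(a) and (c), it is given by a point of $\widetilde\cT$ close to $y$.

\smallskip\noindent
\textbf{Step 2: the constraints.} By Step 1, near $y$ the space $\cS$ is homeomorphic to the zero set of the smooth map
\begin{equation}\label{eq:Psi}
\begin{gathered}
\Psi\colon\widetilde\cT\to\textstyle\bigoplus_iNH_i\oplus\bR^k\oplus\bR^N\oplus E',\\
\Psi=\bigl(u_Y(q_i)\bmod H_i,\ \ h(u(o_j)),\ \ p-\hat p(\nu,u|_K),\ \ e'\bigr).
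\end{gathered}
\end{equation}
Let $d_0\Psi$ be its derivative along the directions in which $r$ and $\tilde\tau$ are constant. Eliminating $\dot p$ and $\dot e'$ identifies the kernel of $d_0\Psi$ at $y$ with the kernel of the linearization.

Suppose $y$ is regular in this model. Any value of $d\Psi$ can be realized by a variation $(\xi,\dot p,\dot e')$ with $\xi$ smooth and compactly supported. This variation violates the linearized equation by a compactly supported form. By regularity, we can remove the error without changing the value of $d\Psi$. So $d_0\Psi$ is onto at $y$, and hence at nearby points.

Conversely, let $y'\in\cS$ be a nearby point, and let $\eta$ be a compactly supported form on its curve. By Step 1 we can solve $D'\xi+m'\dot e'=\eta$. Subtract a tangent vector of $\widetilde\cT$, with $\dot r=\dot{\tilde\tau}=0$, that has the same image under $d\Psi$. The result has $\dot e'=0$ and $\dot p=d\hat p$, and it satisfies the linearized slice conditions. So it solves the linearized problem with right side $\eta$. Our choices also define a local model centered at $y'$, which allows at least these variations and has at most these slice conditions. Thus $y'$ is regular, and $\cS^{\reg}$ is open.

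\smallskip\noindent
\textbf{Step 3: conclusion.} Near a regular point, $\Psi^{-1}(0)$ is a manifold with corners on which $r$ and $\tilde\tau$ are part of a coordinate system. The limits of $v$ at the punctures are among the parameters $c$, so they are smooth. This gives property 2). Since $\dim B=-3\chi-\#\{\text{punctures}\}+2\#\{q_i\}$, the dimension is
\[
\operatorname{rank}_\bR E+\ind D_x+\dim B+(k-1)-2\#\{q_i\}-k=\operatorname{rank}_\bR E+\ind-1 .
\]

By Step 1, a continuous map to $\Psi^{-1}(0)$ is smooth exactly when $\nu$, $e$ and all $u|_K$ are smooth. By Lemma~\ref{lem:change}, this condition does not depend on the local model. So all transition maps are smooth, and property 1) holds. Together with Lemma~\ref{lem:proper}, this makes $\cS^{\reg}$ a smooth orbifold with corners. \qed

\end{document}
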